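\documentclass[12pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ER}{\mathsf{ER}}
\newcommand{\RAT}{\mathsf{RAT}}
\newcommand{\SBC}{\mathsf{SBC}}
\newcommand{\GER}{\mathsf{GER}}
\newcommand{\SPR}{\mathsf{SPR}}
\newcommand{\DRAT}{\mathsf{DRAT}}
\newcommand{\DSR}{\mathsf{DSR}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\lneg}[1]{\overline{#1}}

\title{Lower bounds for extended resolution with a subquadratic number of extension variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
  Extended resolution~($\ER$) adds to resolution the ability to define new variables. For formulas with $n$~variables, to our knowledge no superpolynomial lower bound was known even for proofs that define only $n$~new ones. We show that $\ER$~proofs of random $O(\log n)$-CNF formulas have size~$2^{\Omega(n)}$ if they use $O(n)$~extension variables, and size~$2^{\Omega(n^{\varepsilon}/\log^2 n)}$ if they use~$n^{2-\varepsilon}$. The definitions may be nested to any depth, and the proof may be any directed acyclic graph. The same bounds hold for~$\DRAT$, with new variables and arbitrary deletion, in terms of the number of clause additions not justified by unit propagation. We also show that $\SPR^-$, which has neither new variables nor deletion, is exponentially separated from $\ER$ with $n^{2-\varepsilon}$~extension variables. The proofs treat the formula as the input to a monotone circuit determined by the extension, and then take a union bound over all extensions.
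\end{abstract}

\section{Introduction}

Mathematical arguments often use statements that do not follow from their hypotheses. We declare that a fresh symbol abbreviates an expression, or that some interchangeable objects come in a convenient order. Such a statement is harmless because any counterexample can be adjusted to satisfy it. In propositional logic, the first kind of assumption gives extended resolution~\cite{Tse68}, and the redundancy rules of~$\DRAT$~\cite{JHB12,WHH14} and its relatives allow both kinds. These systems are equivalent to Extended Frege~\cite{CR79,KRHB20,BT21}, and no superpolynomial lower bounds are known for them.\footnote{All proofs in this paper are refutations of formulas in conjunctive normal form.}

Existing lower bounds weaken the systems until useful assumptions become hard to make. New variables are forbidden, the clauses of the formula must be kept, and one shows that few redundant clauses are then of any help. We weaken the systems in a different way. A proof may make any assumption that the full system allows, and we limit only how many it makes. For formulas with $n$~variables, we prove exponential lower bounds when the limit is~$n^{2-\varepsilon}$.

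\subsection{Motivation}

\subsubsection{Proof complexity}

The number of extension variables interpolates between resolution and~$\ER$. While this number is small, lower bounds come from resolution. The definitions of $r$~extension variables mention at most~$2r$ of the original variables, and branching on those turns an $\ER$~proof into a resolution proof that is larger by a factor of~$2^{O(r)}$. This reasoning says nothing once $r \geq n/2$, since every unsatisfiable formula has a resolution proof of size~$O(2^n)$. From that point on, the extension variables can be the gates of a deep circuit that reads the whole assignment, and there is no reason for restrictions to simplify them.

The same threshold appears in the study of proofs without new variables. Buss and Thapen~\cite{BT21} asked whether $\DRAT$ without new variables simulates~$\ER$. Chi~\cite{Chi26} showed that this amounts to asking whether extension variables can always be recycled so that $n + O(1)$ names are in use at a time. A more basic question is whether short proofs ever need more than linearly many extension variables in total. We show that they do.

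\subsubsection{SAT solving}

Solvers certify unsatisfiability with $\DRAT$~proofs. Learning a clause and forgetting a clause correspond to steps of two simple kinds: additions justified by unit propagation, and deletions. The remaining steps record whatever reasoning the solver does beyond resolution, such as defining variables or breaking symmetries. Our lower bounds charge only for those steps. They therefore apply to every solver that makes few of them, however it chooses them.

\subsection{Background}

The superscript~``$-$'' marks a system that may not use new variables. Exponential lower bounds were proved for~$\GER^-$ by Kullmann~\cite{Kul99}, for~$\RAT^-$ by Buss and Thapen~\cite{BT21}, and for~$\SBC^-$ by Yolcu~\cite{Yol24}. The relative strengths of these three systems were determined by Yolcu and Heule~\cite{YH23} and Yolcu~\cite{Yol24}. None of the three allows clauses to be deleted permanently. With deletion, the systems without new variables collapse to~$\DRAT^-$~\cite{BT21,Chi26}. It simulates set propagation redundancy~($\SPR^-$)~\cite{HKB20}, which already has short proofs of the pigeonhole principle and of Tseitin formulas~\cite{BT21}. The most general system of the family is substitution redundancy with deletion and new variables~($\DSR$).

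Other lower bounds allow many extension variables but restrict either their form or the shape of the proof. Alekhnovich, Ben-Sasson, Razborov, and Wigderson~\cite{ABRW04} and Sokolov~\cite{Sok22} treat variables that each depend on a few original variables. Braun~\cite{Bra26} and Pang~\cite{Pan26} treat resolution over parities and over low-degree polynomials. The work closest to ours is by de~Rezende, Engstr\"om, Ghannane, and Risse~\cite{dREGR26}. They prove superpolynomial lower bounds for tree-like proofs whose lines come from an arbitrary family that is much smaller than the family of formulas. We borrow their idea of a union bound that exploits this difference in size. Our proofs need not be tree-like.

\subsection{Results}

The \emph{weight} of a $\DSR$~proof is the number of variables changed by the witness of a step, summed over all steps (see Section~\ref{sec:redundancy}). Deletions and additions justified by unit propagation have weight zero, and every other $\DRAT$~step has weight one. Let
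\begin{equation*}
  \varphi(n, r) := \frac{n^2}{(n + r) \log^2 (2 + r/n)}.
\end{equation*}
This quantity is $\Omega(n)$ for $r = O(n)$, and it is $\Omega(n^\varepsilon / \log^2 n)$ for $r = n^{2 - \varepsilon}$ with $0 < \varepsilon < 1$.

\begin{theorem}\label{thm:random}
  Fix $K \geq 24$ and let $k = \lceil K \log n \rceil$. Let $\Gamma$ be a random $k$-CNF formula with $n$~variables and $n 2^k$~clauses. With probability $1 - o(1)$, the formula~$\Gamma$ is unsatisfiable and the following holds for all $r \leq n^2 / \log^4 n$. Every $\ER$~proof of~$\Gamma$ with at most $r$~extension variables, and every $\DSR$~proof of~$\Gamma$ of weight at most~$r$, has size~$2^{\Omega(\varphi(n, r))}$.
\end{theorem}

Random formulas may well be hard for unrestricted~$\ER$. The next result shows that the limit on the number of extension variables by itself causes an exponential loss, even in comparison with a system that has no new variables at all.

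\begin{theorem}\label{thm:separation}
  For infinitely many~$n$ there is a formula with $n$~variables and $n^{O(1)}$~clauses that satisfies the lower bounds of Theorem~\ref{thm:random} and has proofs of size~$n^{O(1)}$ in~$\SPR^-$, and hence also in $\DRAT^-$ and~$\ER$.
\end{theorem}

Both theorems come from lower bounds on width, which tolerate any polynomial number of extension variables. The quadratic limit enters only when we pass from width to size.

\begin{theorem}\label{thm:width}
  Fix an integer $c \geq 4$ and let $\Gamma$ be as in Theorem~\ref{thm:random}, with $K \geq 4(c + 2)$. With probability $1 - o(1)$, every $\ER$~proof of~$\Gamma$ with at most $n^c$~extension variables contains a clause with $\Omega(n / \log n)$~literals.
\end{theorem}

These results have two limitations. First, our formulas have more than $n^2$~clauses, so the number of extension variables that we handle is superlinear in the number of variables but not in the size of the formula. Second, we do not settle whether $\DRAT^-$ simulates~$\ER$, because a $\DRAT^-$~proof may have any weight.

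The argument never looks at what the extension variables compute. Once their definitions are fixed, the existence of a narrow proof is a monotone property of the set of input clauses, and a circuit of moderate size decides it. We show that such a circuit accepts our random formulas with probability far below~$2^{-n}$. The probability is small enough for a union bound over all possible definitions, so the prover gains nothing by choosing them after seeing the formula. Section~\ref{sec:reduction} gives this reduction, and Sections~\ref{sec:random} and~\ref{sec:separation} supply the circuit lower bounds.

\section{Preliminaries}

Logarithms are in base two, and $[n] := \{1, \dots, n\}$. The variables of the formula being refuted are always among $x_1, \dots, x_n$.

\subsection{Propositional logic}

A \emph{clause} is a set of literals with no complementary pair, and a \emph{formula} is a set of clauses. The empty clause is~$\bot$. For a partial assignment~$a$, we write $\lneg{a}$ for the clause consisting of the literals that $a$ makes false.

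A \emph{substitution}~$\tau$ sends each variable to a literal or to one of the constants $0$~and~$1$. It acts on literals, constants, and sets of them in the natural way. A partial assignment is viewed as the substitution that fixes all unassigned variables. A set of literals and constants is \emph{trivial} if it contains~$1$ or a complementary pair. We identify a nontrivial set with the clause formed by its literals. For a formula~$\Gamma$, the formula~$\tau(\Gamma)$ consists of the nontrivial sets~$\tau(D)$ with $D \in \Gamma$.

We write $\Gamma \vdash_1 L$ if $L$ is trivial or if unit propagation on~$\Gamma$, started from the assignment that falsifies~$L$, reaches a conflict. This relation is preserved when $\Gamma$ or~$L$ is enlarged.

\subsection{Resolution and extended resolution}

A \emph{resolution derivation} from~$\Gamma$ is a sequence of clauses, each of which belongs to~$\Gamma$, is the resolvent of two earlier clauses, or contains an earlier clause. Its \emph{size} is its length, and it is a \emph{proof} of~$\Gamma$ if it ends in~$\bot$. Applying a partial assignment~$a$ to every clause of a proof of~$\Gamma$ and discarding the satisfied clauses gives a proof of~$a(\Gamma)$. We use two standard facts about unit propagation~\cite[Section~1.1]{BT21}.

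\begin{lemma}\label{lem:up}
  If $\Gamma \vdash_1 L$, then $\theta(\Gamma) \vdash_1 \theta(L)$ for every substitution~$\theta$. If $\Gamma \vdash_1 C$ for a clause~$C$, and $\Gamma$~and~$C$ mention $N \geq 1$ variables in total, then $C$ has a resolution derivation from~$\Gamma$ of size~$O(N)$ that mentions no other variables.
\end{lemma}

\begin{definition}
  An \emph{extension} with $R$~variables is a list of definitions $y_j \leftrightarrow f_j$ for $j \in [R]$, where $f_j$ is a Boolean function of at most three of the variables $x_1, \dots, x_n, y_1, \dots, y_{j-1}$. We identify it with the formula~$\Lambda$ that contains, for each~$j$, all clauses over~$y_j$ and the arguments of~$f_j$ that follow from the $j$th~definition. An \emph{$\ER$~proof} of~$\Gamma$ consists of an extension~$\Lambda$ and a resolution proof of~$\Gamma \cup \Lambda$ over the variables $x_i$~and~$y_j$. Its size is $R$ plus the size of the resolution proof.
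\end{definition}

Tseitin's rule is the case where each~$f_j$ is a conjunction of two literals, so our lower bounds hold for the usual definition as well. Every assignment to $x_1, \dots, x_n$ extends to one that satisfies~$\Lambda$.

\subsection{Redundancy criteria}\label{sec:redundancy}

We use the following form of substitution redundancy~\cite{Reb23,Chi26}, which includes the original rule of Buss and Thapen~\cite{BT21}.

\begin{definition}\label{def:sr}
  A substitution~$\tau$ is a \emph{witness} for a clause~$C$ with respect to a formula~$\Gamma$ if
  \begin{equation*}
    \Gamma \vdash_1 C \cup \tau(D) \quad \text{for every } D \in \Gamma \cup \{C\}.
  \end{equation*}
  The \emph{weight} of~$\tau$ is the number of variables~$v$ with $\tau(v) \neq v$.
\end{definition}

\begin{definition}
  A \emph{$\DSR$~proof} of~$\Gamma$ is a sequence $(\Gamma_1, \dots, \Gamma_S)$ with $\Gamma_1 = \Gamma$ and $\bot \in \Gamma_S$, in which each~$\Gamma_{i+1}$ arises from~$\Gamma_i$ by deleting a clause or by adding a clause together with a witness for it with respect to~$\Gamma_i$. Clauses and witnesses may mention any variables. The \emph{size} of the proof is~$S$, and its \emph{weight} is the sum of the weights of its witnesses.
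\end{definition}

The identity is a witness for~$C$ exactly when $\Gamma \vdash_1 C$. In particular, resolution steps have weight zero. If $C$ is a blocked clause or a resolution asymmetric tautology for the literal~$p$, then the assignment that only makes $p$ true is a witness. Thus every $\DRAT$~proof is a $\DSR$~proof whose weight is the number of additions not justified by unit propagation. Similarly, a clause that is set-blocked for~$L$ has a witness of weight~$|L|$.

An \emph{$\SPR^-$~proof} is a $\DSR$~proof without deletion and without new variables in which the witness for each clause~$C$ is either the identity or an assignment to the variables of~$C$ that satisfies~$C$. Both $\DRAT^-$ and~$\ER$ simulate~$\SPR^-$~\cite{BT21}.

\section{Reduction to monotone circuits}\label{sec:reduction}

A single redundancy step may add a long clause, and expressing that clause by an extension takes many variables. Most of them play only a brief role, and we need a way to avoid paying for them.

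\begin{definition}
  Let $X$ be a set of variables. An \emph{$X$-proof} is a resolution proof in which every clause mentions at most two variables outside~$X$. Its \emph{$X$-width} is the largest number of variables of~$X$ mentioned by one of its clauses.
\end{definition}

\subsection{Removing redundancy steps}

Kiesl, Rebola-Pardo, Heule, and Biere~\cite{KRHB20} simulate $\DRAT$ in~$\ER$ by giving a variable a new name whenever a step changes it. We follow their approach and keep track of the variables that can share a long clause.

\begin{lemma}\label{lem:translation}
  Suppose that $\Gamma$ has a $\DSR$~proof of size~$S$ and weight at most~$r$, and let $N = n + 2r$. Then there are an extension~$\Lambda$ with at most $r(N + 2)$~variables and a set $X \supseteq \{x_1, \dots, x_n\}$ of at most~$N$ variables such that $\Gamma \cup \Lambda$ has an $X$-proof of size $O(SN(|\Gamma| + S + N))$.
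\end{lemma}
\begin{proof}
  We go through the proof $(\Gamma_1, \dots, \Gamma_S)$ while building $\Lambda$, the set~$X$, and a resolution derivation. We maintain a substitution~$\theta$ that sends every variable of the $\DSR$~proof to a member of~$X$ or to~$0$. The invariant at step~$i$ is that all clauses of~$\theta(\Gamma_i)$ are \emph{available}, meaning that they lie in~$\Gamma \cup \Lambda$ or have been derived. Initially $X = \{x_1, \dots, x_n\}$, and $\theta$ fixes these variables and sends all others to~$0$. At the end, $\bot$ is available.

  A deletion preserves the invariant. Suppose that a clause~$C$ is added with witness~$\tau$. If $\theta(C)$ is trivial, there is nothing to do. If $\tau$ is the identity, then $\Gamma_i \vdash_1 C$ and we derive~$\theta(C)$ by Lemma~\ref{lem:up}. So suppose that $\tau$ has positive weight and that $\theta(C) = p_1 \lor \dots \lor p_s$, where $0 \leq s \leq N$.

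  Add the definitions $e_0 \leftrightarrow 0$ and $e_j \leftrightarrow (e_{j-1} \lor p_j)$ for $j \in [s]$. Put $e := e_s$ into~$X$ and leave the other~$e_j$ outside. By induction on~$j$, derive the clauses $\lneg{e_j} \lor p_1 \lor \dots \lor p_j$ and $e_j \lor \lneg{p_\ell}$ for $\ell \leq j$. This takes $O(N^2)$~steps, uses at most two variables outside~$X$ per clause, and yields
  \begin{equation}\label{eq:control}
    \lneg{e} \lor \theta(C), \qquad e \lor \lneg{p_1}, \quad \dots, \quad e \lor \lneg{p_s}.
  \end{equation}
  Call a variable~$v$, and each of its literals, \emph{moved} if $\tau(v) \neq v$. For each moved~$v$, put a new variable~$v'$ into~$X$, defined to equal~$\theta(v)$ if $e$ is true and $\theta(\tau(v))$ if $e$ is false. Let $\theta'$ send each moved~$v$ to~$v'$ and agree with~$\theta$ elsewhere. For each moved literal~$p$, the sets
  \begin{equation}\label{eq:moved}
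    \bigl\{\lneg{e},\ \theta'(p),\ \lneg{\theta(p)}\bigr\}
    \qquad \text{and} \qquad
    \bigl\{e,\ \theta'(p),\ \lneg{\theta(\tau(p))}\bigr\}
  \end{equation}
  are trivial or belong to~$\Lambda$.

  Let $D \in \Gamma_i \cup \{C\}$ be such that $\theta'(D)$ is nontrivial. We derive~$\theta'(D)$ by two applications of Lemma~\ref{lem:up}, both to available clauses over~$X$.
  \begin{enumerate}
  \item We derive $\lneg{e} \lor \theta'(D)$. Start from the assignment that falsifies this clause. Unless a conflict occurs first, the first sets in~\eqref{eq:moved} falsify~$\theta(p)$ for each moved $p \in D$. For the other $p \in D$ we have $\theta(p) = \theta'(p)$. Hence $\theta(D)$ is falsified. This is a conflict by the invariant if $D \in \Gamma_i$, and by~\eqref{eq:control} if $D = C$.
  \item We derive $\theta'(D)$. Start from the assignment that falsifies it. The clause just derived makes $e$ false. Unless a conflict occurs first, \eqref{eq:control} then falsifies~$\theta(C)$, and the second sets in~\eqref{eq:moved} falsify~$\theta(\tau(D))$. By Definition~\ref{def:sr} and Lemma~\ref{lem:up}, we have $\theta(\Gamma_i) \vdash_1 \theta(C \cup \tau(D))$, so a conflict follows.
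  \end{enumerate}
  The invariant now holds with~$\theta'$ in place of~$\theta$.

  A step of weight $w \geq 1$ adds at most $w + 1 \leq 2w$ variables to~$X$ and at most~$N$ outside it. Each step costs $O(N^2 + (|\Gamma| + S)N)$~clauses. The stated bounds follow.
\end{proof}

\subsection{Making proofs narrow}

The next lemma is the size--width relation of Ben-Sasson and Wigderson~\cite{BW01}. We repeat their argument to check that only the variables in~$X$ matter.

\begin{lemma}\label{lem:size-width}
  Let $|X| = N$, let $h \in [N]$, and let $\Delta$ be a formula whose clauses have at most $h$~literals. If $\Delta$ has an $X$-proof of size less than $\exp(h^2 / 2N)$, then it has an $X$-proof of $X$-width at most~$2h$.
\end{lemma}
\begin{proof}
  Call a clause \emph{fat} if it mentions more than~$h$ variables of~$X$, and let $q = 1 - h/2N$. We claim, for every such~$\Delta$ and every integer $t \geq 0$, that an $X$-proof~$\Pi$ of~$\Delta$ with fewer than~$q^{-t}$ fat clauses can be replaced by an $X$-proof of $X$-width at most $h + t$ that mentions only variables of~$\Pi$. The lemma is the case $t = h$, since $q^{-h} \geq \exp(h^2 / 2N)$.

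  We use induction on~$t$ plus the number of variables in~$\Pi$. If there is no fat clause, then $\Pi$ itself works. Otherwise $t \geq 1$, and some literal~$p$ over~$X$ occurs in at least an $h/2N$~fraction of the fat clauses. Making $p$ true leaves a proof with fewer than~$q^{-(t-1)}$ fat clauses, so the restricted formula has an $X$-proof of $X$-width at most $h + t - 1$. Adding~$\lneg{p}$ to its clauses gives a derivation of~$\lneg{p}$ from~$\Delta$ of $X$-width at most $h + t$. Making $p$ false leaves a proof with fewer variables, so that restricted formula has an $X$-proof of $X$-width at most $h + t$. Each input clause of this last proof lies in~$\Delta$ or is the resolvent of~$\lneg{p}$ with a clause of~$\Delta$. Joining the two parts proves the claim.
\end{proof}

\subsection{Ruling out narrow proofs}

Let $\cA$ be an indexed family of clauses over $x_1, \dots, x_n$, in which a clause may occur under several indices. We consider monotone circuits with one input for each index, binary AND and OR gates, and constants. A subfamily of~$\cA$ is given to a circuit as its characteristic vector.

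\begin{definition}
  A monotone circuit over~$\cA$ is \emph{sound} if it rejects every satisfiable subfamily. A distribution on subfamilies of~$\cA$ is \emph{$(\beta, c)$-hard} if every sound monotone circuit with at most $2^{\beta n}$~nodes accepts a random subfamily with probability at most~$2^{-n^{c+1}}$.
\end{definition}

Sound circuits are a variant of the unsatisfiability certificates of Hrube\v{s} and Pudl\'ak~\cite{HP17} and of the monotone satisfiability functions in~\cite{GP18,FPPR22}. What matters for us is that the acceptance probability is much smaller than the reciprocal of the circuit size.

\begin{lemma}\label{lem:narrow}
  For every $\beta > 0$ there is $\gamma > 0$ with the following property. Fix an integer $c \geq 1$, let $|\cA| = n^{O(1)}$, and draw~$\Gamma$ from a $(\beta, c)$-hard distribution. With probability $1 - o(1)$, for every extension~$\Lambda$ with at most $n^c$~variables and every set $X \supseteq \{x_1, \dots, x_n\}$ of original and extension variables, the formula $\Gamma \cup \Lambda$ has no $X$-proof of $X$-width at most~$2h$, where
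  \begin{equation*}
    N := |X| \qquad \text{and} \qquad h := \left\lfloor \frac{\gamma n}{\log (2N/n)} \right\rfloor.
  \end{equation*}
\end{lemma}
\begin{proof}
  By adding unused definitions, we may assume that $\Lambda$ has exactly $R = n^c$ variables. Fix $\Lambda$ and~$X$. Let $\cC$ be the set of clauses over the $n + R$ variables that mention at most~$2h$ variables in~$X$ and at most two outside it. Then $|\cC| \leq (eN/h)^{2h} n^{O(1)}$. Write $\ell = \log(2N/n) \geq 1$ and take $\gamma < 1$. Since $h \log(eN/h)$ increases with~$h$ for $h \leq N$,
  \begin{equation*}
    h \log \frac{eN}{h}
    \leq \frac{\gamma n}{\ell} \log \frac{e \, 2^{\ell - 1} \ell}{\gamma}
    \leq \gamma \Bigl( 2 + \log \frac{1}{\gamma} \Bigr) n.
  \end{equation*}
  We choose~$\gamma$ so that $|\cC| \leq 2^{\beta n / 4}$ for large~$n$.

  We build a monotone circuit with a node~$v_{C,t}$ for each $C \in \cC$ and $0 \leq t \leq |\cC|$. The node~$v_{C,0}$ is the constant~$1$ if $C \in \Lambda$, and otherwise it is the OR of the inputs whose clause is~$C$. The node~$v_{C,t+1}$ is the OR of all~$v_{D,t}$ with $D \subseteq C$ and all $v_{D,t} \land v_{E,t}$ such that $C$ is the resolvent of $D$~and~$E$. The output is~$v_{\bot,|\cC|}$. The set of clauses~$C$ with $v_{C,t} = 1$ grows with~$t$ until it stabilizes, which happens by $t = |\cC|$. So the circuit accepts~$\Gamma$ exactly when $\Gamma \cup \Lambda$ has a resolution proof consisting of clauses from~$\cC$.

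  If $\Gamma$ is satisfiable then so is $\Gamma \cup \Lambda$, and hence the circuit is sound. It has $O(|\cA| + |\cC|^3) \leq 2^{\beta n}$ nodes. It therefore accepts~$\Gamma$ with probability at most~$2^{-n^{c+1}}$. The number of pairs $(\Lambda, X)$ is at most
  \begin{equation*}
    \bigl( 256 (n + R)^3 \bigr)^R \, 2^{R} = 2^{O(n^c \log n)},
  \end{equation*}
  and a union bound finishes the proof.
\end{proof}

Combining the three lemmas reduces all of our lower bounds to the construction of hard distributions.

\begin{theorem}\label{thm:generic}
  Fix $\beta > 0$ and an integer $c \geq 4$. Let $\cA$ consist of $n^{O(1)}$~clauses with $O(\log n)$~literals each, and draw~$\Gamma$ from a $(\beta, c)$-hard distribution. With probability $1 - o(1)$, both of the following hold.
  \begin{enumerate}
  \item Every $\ER$~proof of~$\Gamma$ with at most $n^c$~extension variables contains a clause with $\Omega(n / \log n)$~literals.
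  \item For all $r \leq n^2 / \log^4 n$, every $\ER$~proof of~$\Gamma$ with at most $r$~extension variables, and every $\DSR$~proof of~$\Gamma$ of weight at most~$r$, has size~$2^{\Omega(\varphi(n, r))}$.
  \end{enumerate}
\end{theorem}
\begin{proof}
  Assume that $\Gamma$ satisfies the conclusion of Lemma~\ref{lem:narrow}, and note that $h = \Omega(n / \log n)$ for every choice of~$X$. The first item follows by letting $X$ contain all variables.

  For the second item, consider a proof of size~$S$. We obtain an extension~$\Lambda$ with at most $n^4$~variables, a set~$X$ of size $N \leq n + 2r$, and an $X$-proof of $\Gamma \cup \Lambda$ of size $(S + n)^{O(1)}$. For~$\ER$ we let $X$ contain all variables, and for~$\DSR$ we use Lemma~\ref{lem:translation}. The clauses of $\Gamma \cup \Lambda$ have at most $h$~literals for large~$n$, so Lemmas~\ref{lem:size-width} and~\ref{lem:narrow} give
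  \begin{equation*}
    (S + n)^{O(1)} \geq \exp(h^2 / 2N) = 2^{\Omega(\varphi(n, r))}.
  \end{equation*}
  The last step uses $N \leq 2(n + r)$ and $\log(2N/n) \leq 2 \log(2 + r/n)$. In the given range of~$r$ we have $\varphi(n, r) = \Omega(\log^2 n)$, and therefore $S = 2^{\Omega(\varphi(n, r))}$.
\end{proof}

\section{Lower bound for random formulas}\label{sec:random}

Fix an integer $c \geq 4$ and a constant $K \geq 4(c + 2)$. Let
\begin{equation*}
  k = \lceil K \log n \rceil, \qquad m = n 2^k, \qquad
  b = \lfloor n / 64k \rfloor, \qquad s = \lfloor 2^{k/4} \rfloor.
\end{equation*}
We sample a random $k$-CNF formula in two stages. First we choose sets $V_1, \dots, V_m$ of $k$~variables, independently and uniformly. Then we choose $\sigma = (\sigma_1, \dots, \sigma_m)$, where the~$\sigma_i$ are independent uniform assignments to the sets~$V_i$. The formula is $\Gamma_\sigma := \{\lneg{\sigma_1}, \dots, \lneg{\sigma_m}\}$. From the first stage we need only a standard expansion property.

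\begin{lemma}\label{lem:expansion}
  With probability $1 - o(1)$, every set $I \subseteq [m]$ of size~$b$ satisfies $\bigl| \bigcup_{i \in I} V_i \bigr| \geq bk/2$.
\end{lemma}
\begin{proof}
  Let $u = \lfloor bk/2 \rfloor \leq n/128$. If the property fails, then some~$b$ of the sets~$V_i$ lie in one set of $u$~variables. Since $m \leq 4^k$, this has probability at most
  \begin{equation*}
    m^b \Bigl( \frac{en}{u} \Bigr)^{u} \Bigl( \frac{u}{n} \Bigr)^{bk}
    \leq \Bigl( \frac{16 e u}{n} \Bigr)^{bk/2}
    \leq \Bigl( \frac{e}{8} \Bigr)^{bk/2} = o(1). \qedhere
  \end{equation*}
\end{proof}

Fix sets~$V_i$ with this property. Let $\cA$ be the family of clauses~$\lneg{a}$, indexed by the pairs $(i, a)$ where $i \in [m]$ and $a$ is an assignment to~$V_i$. We view~$\Gamma_\sigma$ as the subfamily with indices $(i, \sigma_i)$.

The circuit lower bound uses bottleneck counting~\cite{HC99} in its symmetric form~\cite{BU99}, as do the cutting planes lower bounds for random formulas~\cite{HP17,FPPR22}. The difference lies in the parameters. A formula carries far more randomness than an assignment, so we can afford much larger covers on the side of the formulas. This makes the error on that side very small.

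\begin{lemma}\label{lem:random-hard}
  For large~$n$, the distribution of~$\Gamma_\sigma$ is $(1/300, c)$-hard.
\end{lemma}
\begin{proof}
  Consider a sound monotone circuit with at most $2^{n/300}$~nodes. For an assignment $\alpha \in \{0,1\}^n$, let $U_\alpha$ be the subfamily of~$\cA$ consisting of the clauses that $\alpha$ satisfies. The circuit rejects every~$U_\alpha$. We say that $\sigma$ and~$\alpha$ \emph{meet at}~$i$ if $\alpha$ extends~$\sigma_i$.

  We visit the nodes in topological order and discard some of the tuples~$\sigma$ and some of the assignments~$\alpha$. Those not yet discarded are \emph{live}. For a node~$v$, let $P_v$ be the set of live~$\sigma$ such that $v$ outputs~$1$ on~$\Gamma_\sigma$. Let $Q_v$ be the set of live~$\alpha$ such that $v$ outputs~$0$ on~$U_\alpha$. A set $I \subseteq [m]$ \emph{covers} $\sigma \in P_v$ at~$v$ if $\sigma$ meets every member of~$Q_v$ at some index in~$I$. It covers $\alpha \in Q_v$ at~$v$ if $\alpha$ meets every member of~$P_v$ at some index in~$I$. We maintain the following for every visited node~$v$:
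  \begin{quote}
    At~$v$, each $\sigma \in P_v$ has a cover of size at most~$s$, and each $\alpha \in Q_v$ has a cover of size at most~$b$.
  \end{quote}
  Later discarding preserves this, since $P_v$ and~$Q_v$ only shrink. At the input $(i, a)$, the set~$\{i\}$ covers everything. At a constant, one of $P_v$ and~$Q_v$ is empty, so the empty set covers everything.

  \begin{description}
  \item[Case 1:] \textit{$v$ is an AND gate.}
    Each $\alpha \in Q_v$ lies in~$Q_u$ for an input~$u$ of~$v$, and $P_v \subseteq P_u$. So $\alpha$ has a cover of size at most~$b$ at~$v$. Fix one for each~$\alpha$. We discard every $\sigma \in P_v$ that has no cover of size at most~$s$.

    To count these, we associate with such a~$\sigma$ a sequence of distinct indices $i_1, \dots, i_s$. Suppose that $i_1, \dots, i_j$ have been chosen and $j < s$. They do not cover~$\sigma$, so some $\alpha \in Q_v$ meets~$\sigma$ at none of them. Take the lexicographically first such~$\alpha$. Its cover contains an index~$i_{j+1}$ at which it meets~$\sigma$, and this index is new. The choice of~$\alpha$ depends only on $i_1, \dots, i_j$ and $\sigma_{i_1}, \dots, \sigma_{i_j}$. In turn, $\alpha$ and the position of~$i_{j+1}$ in its cover determine $i_{j+1}$ and~$\sigma_{i_{j+1}}$. Thus a list in~$[b]^s$ determines $s$~distinct components of~$\sigma$. The discarded fraction of all tuples is at most $(b 2^{-k})^s \leq 2^{-s}$.

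  \item[Case 2:] \textit{$v$ is an OR gate.}
    Each $\sigma \in P_v$ lies in~$P_u$ for an input~$u$ of~$v$, and $Q_v \subseteq Q_u$. So $\sigma$ has a cover of size at most~$s$ at~$v$. We discard every $\alpha \in Q_v$ that has no cover of size at most~$b$.

    We count as before with the roles exchanged. At each of $b$~stages, take the first $\sigma \in P_v$ that meets~$\alpha$ at none of the chosen indices, and choose an index in the cover of~$\sigma$ at which they meet. A list in~$[s]^b$ then determines $b$~distinct indices~$i$ and the values of~$\alpha$ on the corresponding sets~$V_i$. By expansion these sets contain at least $bk/2$~variables. The discarded fraction of all assignments is at most $s^b 2^{-bk/2} \leq 2^{-bk/4}$.
  \end{description}

  For large~$n$ we have $2^{n/300} \cdot 2^{-bk/4} \leq 1/2$, so at least half of all assignments are live at the end. They all lie in~$Q_o$, where $o$ is the output node. If some~$\sigma$ lay in~$P_o$, then each of them would falsify one of at most~$s$ clauses of~$\Gamma_\sigma$. This is impossible because $s 2^{-k} < 1/2$. Hence every~$\sigma$ for which the circuit accepts~$\Gamma_\sigma$ has been discarded. Since $s \geq n^{c+2}$, the acceptance probability is at most $2^{n/300} \cdot 2^{-s} \leq 2^{-n^{c+1}}$.
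\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:random} and~\ref{thm:width}]
  The expected number of satisfying assignments is $2^n (1 - 2^{-k})^m \leq (2/e)^n$, so the formula is unsatisfiable with probability $1 - o(1)$. By Lemmas~\ref{lem:expansion} and~\ref{lem:random-hard}, with probability $1 - o(1)$ over the sets~$V_i$, the conditional distribution of the formula satisfies the hypothesis of Theorem~\ref{thm:generic}. Its first item gives Theorem~\ref{thm:width}, and its second item with $c = 4$ gives Theorem~\ref{thm:random}.
\end{proof}

\section{Separation using random gadgets}\label{sec:separation}

Let $F$ be a formula with variables $u_1, \dots, u_\nu$. Let $n = \nu k$, and split $x_1, \dots, x_n$ into blocks $B_1, \dots, B_\nu$ of size~$k$. Let $g = (g_1, \dots, g_\nu)$, where $g_i \colon \{0,1\}^{B_i} \to \{0,1\}$. We replace each~$u_i$ by the value of~$g_i$ on its block, as follows.

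Let $\cA$ be the family of clauses~$\lneg{a}$, indexed by the pairs $(D, a)$ where $D \in F$ and $a$ assigns the blocks~$B_i$ such that $u_i$ occurs in~$D$. Write $a_i$ for the part of~$a$ on~$B_i$. The formula $F \circ g$ is the subfamily of those $(D, a)$ for which the values $u_i = g_i(a_i)$ falsify~$D$.

The intuition is that $\SPR^-$ can dismantle the functions~$g_i$ one entry at a time. When they are random, a small extension cannot describe even one of them.

\subsection{Upper bound}

The next lemma is in the spirit of the proofs by Buss and Thapen~\cite[Section~4]{BT21} that $\SPR^-$ can undo xor-ification and lifting.

\begin{lemma}\label{lem:upper}
  If $F$ has an $\SPR^-$~proof of size~$S$ and no~$g_i$ is constant, then $F \circ g$ has an $\SPR^-$~proof of size $S + |F| + O(n 2^k)$.
\end{lemma}
\begin{proof}
  Since $g_i$ is not constant, there are assignments $a_i^0$ and~$a_i^1$ to~$B_i$ that differ in one variable and satisfy $g_i(a_i^0) = 0$ and $g_i(a_i^1) = 1$. Call them the \emph{representatives} of~$B_i$. Let $\ell_i$ be the literal that is true under~$a_i^1$ and false under~$a_i^0$. Let $\rho$ be the set of literals that are true under both representatives of their block.

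  First, for each~$i$ and each assignment~$a$ to~$B_i$ other than the representatives, add the clause~$\lneg{a}$. As witness use the representative~$\tau$ with $g_i(\tau) = g_i(a)$, which satisfies~$\lneg{a}$. To check Definition~\ref{def:sr}, let $E$ be a current clause that $\tau$ does not satisfy. If $E$ does not mention~$B_i$, then $\lneg{a} \cup \tau(E)$ contains~$E$. Otherwise $E$ mentions all of~$B_i$, so $E = \lneg{\tau} \cup \tau(E)$. This is not one of the added clauses, so it belongs to $F \circ g$. Since $g_i(a) = g_i(\tau)$, the clause $\lneg{a} \cup \tau(E)$ belongs to $F \circ g$ as well.

  Next, let $p \in \rho$. Every assignment to the block of~$p$ that falsifies~$p$ has now been excluded. We therefore derive the unit clause~$p$ by fewer than~$2^k$ resolution steps, all of whose conclusions contain~$p$. Let $F^*$ be obtained from~$F$ by replacing each~$u_i$ with~$\ell_i$. Each clause of~$F^*$ now follows by unit propagation: falsifying it and propagating~$\rho$ sets the relevant blocks to representatives that falsify a clause of $F \circ g$. We add all clauses of~$F^*$.

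  At this point every clause contains a literal of~$\rho$ or contains a clause of~$F^*$. Indeed, a clause~$\lneg{a}$ contains a literal of~$\rho$ unless $a$ sets all of its blocks to representatives. In that case it comes from some $D \in F$ and contains the copy of~$D$ in~$F^*$.

  Finally, replay the proof of~$F$ on~$F^*$. Its witnesses assign only variables of the literals~$\ell_i$, and they remain witnesses in the presence of the other clauses. For a clause containing $p \in \rho$, the condition of Definition~\ref{def:sr} holds because of the unit clause~$p$. For a clause containing a member of~$F^*$, it holds because it holds for that member.
\end{proof}

\subsection{Lower bound}

We use the lifting theorem of Garg, G\"o\"os, Kamath, and Sokolov. A \emph{rectangle dag} for~$F$ with \emph{index size}~$L$ is a rooted directed acyclic graph of out-degree at most two in which each node is labeled by a set of the form $A \times B$, where $A \subseteq [L]^\nu$ and $B \subseteq (\{0,1\}^L)^\nu$. The root is labeled by the whole space, and the label of each inner node is contained in the union of the labels of its children. For each leaf there must be one clause of~$F$ that is falsified by $(z_1(p_1), \dots, z_\nu(p_\nu))$ for all $(p, z)$ in its label.

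\begin{theorem}[\cite{GGKS20}]\label{thm:lifting}
  There is an integer~$d$ with the following property. If $F$ is an unsatisfiable formula with $\nu$~variables and every resolution proof of~$F$ contains a clause with at least $w$~literals, then every rectangle dag for~$F$ with index size~$\nu^d$ has $\nu^{\Omega(w)}$~nodes.
\end{theorem}

This theorem concerns a dag that handles all tables~$z$, whereas our circuits may accept only a tiny fraction of the tuples~$g$. We bridge the gap by shattering. A set $Y \subseteq \{0,1\}^U$ \emph{shatters} $Z \subseteq U$ if every function $Z \to \{0,1\}$ extends to a member of~$Y$. Pajor's lemma~\cite{Paj85} states that every $Y$ shatters at least $|Y|$~subsets of~$U$.

Let $F$ be an unsatisfiable Tseitin formula on a bounded-degree expander with $\nu$~edges. It has $O(\nu)$~clauses of bounded length, and each of its resolution proofs contains a clause with $\Omega(\nu)$~literals~\cite{BW01}. Fix an integer $c \geq 4$ and let $k = \lceil (d + c + 2) \log \nu \rceil$. Then $\cA$ consists of $n^{O(1)}$~clauses with $O(\log n)$~literals each.

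\begin{lemma}\label{lem:gadget-hard}
  There is $\beta > 0$ such that, for large~$\nu$ and uniformly random~$g$, the distribution of $F \circ g$ is $(\beta, c)$-hard.
\end{lemma}
\begin{proof}
  Let $U$ be the disjoint union of the sets $U_i := \{0,1\}^{B_i}$, so that $g$ is an element of~$\{0,1\}^U$. Consider a sound monotone circuit, and let $Y$ be the set of~$g$ for which it accepts $F \circ g$. Suppose that $Y$ has density greater than~$2^{-n^{c+1}}$. We show that the circuit has $2^{\Omega(n)}$~nodes.

  By Hoeffding's inequality, the fraction of sets $Z \subseteq U$ with $|Z \cap U_i| < 2^k / 4$ for some~$i$ is at most $\nu \exp(-2^k / 8)$. For large~$\nu$ this is less than the density of~$Y$. By Pajor's lemma, $Y$ therefore shatters a set that has at least $2^k / 4 \geq \nu^d$ elements in every~$U_i$. Passing to a subset, we obtain sets $Z_i \subseteq U_i$ of size~$\nu^d$ whose union is shattered by~$Y$. Identify each~$Z_i$ with~$[\nu^d]$.

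  A tuple $p \in Z_1 \times \dots \times Z_\nu$ is an assignment to $x_1, \dots, x_n$. Let $\cA_p$ be the subfamily of~$\cA$ consisting of the clauses that $p$ satisfies. For each tuple~$z$ of functions $z_i \colon Z_i \to \{0,1\}$, fix some $g^z \in Y$ that extends~$z$. Label each node~$v$ of the circuit by
  \begin{equation*}
    \{p : v \text{ outputs } 0 \text{ on } \cA_p\}
    \times
    \{z : v \text{ outputs } 1 \text{ on } F \circ g^z\}.
  \end{equation*}
  The output node is labeled by the whole space, by soundness and the choice of~$g^z$. The label of an AND or OR gate is contained in the union of the labels of its two inputs. The label of a constant is empty. If $(p, z)$ lies in the label of the input $(D, a)$, then $p$ extends~$a$ and the values~$g^z_i(a_i)$ falsify~$D$. Since $g^z_i(a_i) = g^z_i(p_i) = z_i(p_i)$, the assignment $(z_1(p_1), \dots, z_\nu(p_\nu))$ falsifies~$D$.

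  The circuit, read from its output, is thus a rectangle dag for~$F$ with index size~$\nu^d$. By Theorem~\ref{thm:lifting} it has $\nu^{\Omega(\nu)} = 2^{\Omega(n)}$ nodes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:separation}]
  Take $c = 4$ and choose~$g$ uniformly. By Lemma~\ref{lem:gadget-hard} and Theorem~\ref{thm:generic}, the formula $F \circ g$ satisfies the lower bounds with probability $1 - o(1)$. Also with probability $1 - o(1)$, no~$g_i$ is constant. Tseitin formulas have polynomial-size $\SPR^-$~proofs~\cite[Section~4]{BT21}, so Lemma~\ref{lem:upper} then gives an $\SPR^-$~proof of $F \circ g$ of size~$n^{O(1)}$. Any~$g$ with both properties yields the required formula.
\end{proof}

\end{document}
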